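\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[Growth of Sobolev norms for the Schr\"odinger--KdV system]{Growth of Sobolev norms for the Schr\"odinger--KdV system on the half-line and on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Sobolev norms grow for the Schr\"odinger--KdV system on the half-line and on the real line. When the coupling constants have the same sign, the energy norm is known to stay bounded. In this case we find, for every $s>1$, a dense set of data in $H^s\times H^s$ for which the $H^s$ norm of the Schr\"odinger part exceeds a positive power of $t$ at all large times. Thus the known polynomial upper bounds cannot be replaced by subpolynomial ones. When the coupling constants have opposite signs, we show that the energy bound itself fails: generic data, even among small smooth data, lead to blow-up of the $H^1\times H^1$ norm in finite or infinite time.
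\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long time behavior of the Schr\"odinger--KdV system
\begin{align}\label{SKdV}
\begin{cases}
i\partial_t u+\partial_x^2u=\alpha uv+\beta|u|^2u,\\
\partial_t v+\partial_x^3v+v\partial_xv=\gamma\partial_x(|u|^2),\\
u(x,0)=u_0(x),\quad v(x,0)=v_0(x),
\end{cases}\qquad (x,t)\in\Omega\times\R^+,
\end{align}
where $\Omega=\R^+$ or $\Omega=\R$. The short wave $u$ is complex, the long wave $v$ is real, and $\alpha,\beta,\gamma\in\R$ with $\alpha\gamma\ne0$. On the half-line we impose $u(0,t)=v(0,t)=0$. The system is a model for the interaction of short and long waves in fluids and plasmas. It is not integrable, see \cite{DU}.

The well-posedness theory on $\R$ was developed in \cite{Ts,BOP,CL,Wu,CLS}, among other works, and on $\R^+$ in \cite{CC,CC1,CST}. The behavior for large times depends on the sign of $\alpha\gamma$, because the quadratic part of the energy is $\int\gamma|u_x|^2+\frac\alpha2v_x^2$. If $\alpha\gamma>0$, then data in $H^1\times H^1$ give rise to a global solution, which we call the energy solution, and
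\begin{align}\label{apriori}
\sup_{t\ge0}\|(u,v)(t)\|_{H^1\times H^1}\le C\big(\|(u_0,v_0)\|_{H^1\times H^1}\big).
\end{align}
This is due to Corcho and Linares \cite{CL} on $\R$, and to Cavalcante and Corcho \cite{CC1} on $\R^+$. Compaan, Shin and Tzirakis \cite{CST} proved that on $\R^+$, for $1\le s<\frac52$ and $1\le k<s+1$, the energy solution preserves $H^s\times H^k$ regularity and $\|u(t)\|_{H^s}$ is bounded by a power of $t$. Local decay results on $\R$ can be found in \cite{LM,LZ}. For $\alpha\gamma<0$, it is shown in \cite{CC1} that certain solutions on the left half-line either blow up or have growing weighted $L^2$ norms.

These results leave two questions open. Do the higher norms actually grow when $\alpha\gamma>0$? Does a bound like \eqref{apriori} hold when $\alpha\gamma<0$, at least for small smooth data? We answer both.

The first question is the one Bourgain \cite{B} raised for Hamiltonian PDE, and most constructions of growing solutions use a confining geometry. Large finite growth for the cubic Schr\"odinger equation on $\mathbb T^2$ was obtained in \cite{CKSTT}. Unbounded orbits were obtained for modified nonlinearities in \cite{H}, on $\R\times\mathbb T^2$ in \cite{HPTV}, and recently on $\mathbb T^2$ in \cite{Ch2}. On the line, growth is known for some integrable equations \cite{P,GL} and for the half-wave equation \cite{Ch1}, which is not dispersive. The system \eqref{SKdV} is local, dispersive and unconfined. To our knowledge, no solution on $\R^+$ or $\R$ with an unbounded Sobolev norm was known, for either sign of $\alpha\gamma$.

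\begin{definition}
For $1\le s,k\le\infty$, we denote by $\D^{s,k}$ the space of pairs $(u_0,v_0)\in H^s(\Omega)\times H^k(\Omega)$ with $v_0$ real, subject to $u_0(0)=v_0(0)=0$ when $\Omega=\R^+$.
\end{definition}

Weak solutions are defined in Section \ref{sec:sol}. Every solution which is continuous in $H^1\times H^1$ is a weak solution.

\begin{thm}\label{thm:growth}
There is an absolute constant $C_0$ such that the following holds. Let $1\le k<2s-1<\infty$ and
\begin{align}\label{theta}
0<\theta<\frac{2s-1}{2s+2}\cdot\frac{2s-k-1}{2k+C_0}.
\end{align}
(i) If $\alpha\gamma>0$, then for a dense set of data in $\D^{s,k}$ the energy solution satisfies
\[
\|u(t)\|_{H^s(\Omega)}\ge t^\theta\qquad\text{for all sufficiently large }t.
\]
(ii) For either sign of $\alpha\gamma$, the data which admit a global weak solution with
$\sup_{t\ge0}(1+t)^{-\theta}\big(\|u(t)\|_{H^s}+\|v(t)\|_{H^1}\big)<\infty$ form a meagre subset of $\D^{s,k}$.
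\end{thm}

The theorem covers every $s=k>1$, and by \eqref{apriori} there is no growth for $s=k=1$ and $\alpha\gamma>0$. Together with \cite{CST}, it gives on the half-line
\[
t^{\theta}\le\|u(t)\|_{H^s(\R^+)}\le t^{C},\qquad t\gg1,
\]
for a dense set of data in $\D^{s,s}$, $1<s<\frac52$. On the line, $H^s\times H^s$ regularity is preserved for all $s\ge1$, see \cite{CLS}, and the bound in \eqref{theta} tends to $\frac12$ as $s=k\to\infty$.

\begin{thm}\label{thm:blowup}
Let $\alpha\gamma<0$ and $1\le s,k\le\infty$. The data which admit a global weak solution bounded in $H^1\times H^1$ form a meagre subset of $\D^{s,k}$. In particular, for generic data in $\D^{s,k}$ the maximal $H^1\times H^1$ solution satisfies
\[
\limsup_{t\to T_{max}}\big(\|u(t)\|_{H^1}+\|v(t)\|_{H^1}\big)=\infty .
\]
\end{thm}

Hence the sign condition in \eqref{apriori} is necessary, and no assumption of smallness or smoothness in Sobolev spaces can replace it. The value of $\beta$ plays no role in either theorem. The proofs of the two statements on meagre sets do not use the boundary condition, so they also apply with nonzero boundary data.

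We note the limits of these results. We do not claim that the exponent in \eqref{theta} is optimal, and we do not treat $k\ge2s-1$ when $\alpha\gamma>0$. The data in Theorem \ref{thm:growth} have finite Sobolev regularity, and in neither theorem do we control their spatial decay. Theorem \ref{thm:blowup} does not decide whether $T_{max}$ is finite.

The mechanism is as follows. The triangular numbers $K_m=\frac12m(m-1)$ satisfy
\begin{align}\label{ladder}
K_{m+1}=K_m+m,\qquad K_{m+1}^2=K_m^2+m^3.
\end{align}
This says that a short wave of frequency $-K_m$ and a long wave of frequency $-m$ resonate with a short wave of frequency $-K_{m+1}$. We move a wave packet up this ladder. If $\alpha\gamma>0$, a packet of mass $M$ which climbs to level $n$ absorbs long waves of squared $H^k$ norm about $Mn^{2k+2}$, and acquires a squared $H^s$ norm about $Mn^{4s}$. This explains the condition $k<2s-1$. If $\alpha\gamma<0$, the packet emits long waves as it climbs, and very weak long waves suffice to trigger each step.

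The three waves of each resonance have different velocities, so the amplitudes solve a system of transport equations. The main difficulty in Theorem \ref{thm:growth} is to carry out $n$ steps of this system with a stability constant polynomial in $n$. We design long wave pulses which transfer the packet without changing its shape, to arbitrarily high order, and we show that the linearized transfer map is almost a contraction. In Theorem \ref{thm:blowup} each step is an instability, and we control it by a higher conservation law of a single resonant triad.

Several ingredients have a history. The amplitude equations are those of weakly nonlinear geometric optics \cite{JMR}, which was used to produce cascades on tori in \cite{CF}. For the three-wave system and its sine-Gordon limit see \cite{KRB,La}. Our pulses are a nonlinear version of the composite pulses of quantum control \cite{Le,KLV}. We describe them by plane curves, as in \cite{ZDRB}, and build them by Yoshida's composition trick \cite{Y}. The passage from long time instability to unbounded orbits follows Hani \cite{H} and the Baire category argument of G\'erard and Grellier \cite{GG}.

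The paper is organized as follows. Section \ref{sec:not} fixes notation. In Section \ref{sec:sol} we define weak solutions and the amplitude system. Section \ref{sec:est} states an approximation estimate and two cascade estimates, from which the theorems are deduced in Section \ref{sec:main}. These estimates are proved in Sections \ref{sec:approx} and \ref{sec:casc}. The Appendix contains the lemma on plane curves.

\section{Notation \& function spaces}\label{sec:not}

\subsection{Notation}
We write $w=(u,v)$, $\E=H^1\times H^1$ and $D=-i\partial_x$. A norm without a subscript is the $L^2(\R)$ norm, or the $\ell^2L^2$ norm for a family of functions. The equations in \eqref{SKdV} take the form
\[
(\partial_t-\LL)w=\Q(w,w)+\mathcal C(w),
\]
where $\LL=(i\partial_x^2,-\partial_x^3)$, $\mathcal C(w)=(-i\beta|u|^2u,0)$, and $\Q$ is the symmetric real-bilinear map with $\Q(w,w)=(-i\alpha uv,\partial_x(\gamma|u|^2-\frac12v^2))$. For $m\ge1$ let
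\[
e_m=e^{-i(K_mx+K_m^2t)},\qquad f_m=e^{-i(mx+m^3t)}.
\]
These are free Schr\"odinger and Airy waves, and $e_mf_m=e_{m+1}$ by \eqref{ladder}. Let $\Pi_m$ be the Fourier projection onto $|\xi+K_m|<\frac12$.

\subsection{Function spaces}
Suppose that the functions $\chi_j$ have disjoint supports, and that each of their derivatives is bounded uniformly in $j$. Then for $s\ge0$,
\begin{align}\label{loc}
\sum_j\|\chi_jg\|_{H^s}^2\lesssim\|g\|_{H^s}^2,\qquad
\Big\|\sum_j\chi_jg_j\Big\|_{H^s}^2\lesssim\sum_j\|g_j\|_{H^s}^2 .
\end{align}
This is clear for integer $s$, and follows in general by interpolation.

Let $X^{s,b}$ and $\widetilde X^{k,b}$ be the Bourgain spaces with the space-time Fourier weights $\langle\xi\rangle^s\langle\tau+\xi^2\rangle^b$ and $\langle\xi\rangle^k\langle\tau-\xi^3\rangle^b$. Let $\X^{k,b}(I)$ be the restriction of $X^{1,b}\times\widetilde X^{k,b}$ to $\R\times I$. In the next lemma the linear estimate is from \cite{GTV}, and the bilinear estimates are from \cite{KPV,Wu}; see also \cite[Section 2]{CLS}.

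\begin{lem}\label{lem:Xsb}
Let $k\in\{0,1\}$. There are $b\in(\frac12,1)$ and $b'\in(b-1,0]$ such that for $|I|\le1$ and $t_0\in I$,
\begin{gather*}
\|w\|_{C(I;H^1\times H^k)}\lesssim\|w\|_{\X^{k,b}(I)}\lesssim\|w(t_0)\|_{H^1\times H^k}+|I|^{1+b'-b}\|(\partial_t-\LL)w\|_{\X^{k,b'}(I)},\\
\|\Q(w,w')\|_{\X^{k,b'}(I)}\lesssim\|w\|_{\X^{k,b}(I)}\|w'\|_{\X^{k,b}(I)}.
\end{gather*}
\end{lem}

The cubic term is bounded in $L^2_tH^1_x$ by the algebra property. In particular, \eqref{SKdV} is locally well-posed in $\E(\R)$, and small solutions satisfy $\|w\|_{\X^{1,b}(I)}\lesssim\|w(t_0)\|_\E$ on unit intervals.

\section{Notion of a solution}\label{sec:sol}

\begin{definition}
Let $O$ be an open interval. A weak solution on $O\times[0,T]$ is a pair $w\in L^\infty([0,T];\E(O))$ which solves the two equations of \eqref{SKdV} in the sense of distributions. A global weak solution is a weak solution on $\Omega\times[0,T]$ for every $T$.
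\end{definition}

No boundary condition is required. The equations bound $\partial_tw$ in $L^\infty_tH^{-2}_x$, so $w$ is weakly continuous in $\E$ and has an initial value. By the Arzel\`a--Ascoli theorem, a bounded sequence of weak solutions has a subsequence which converges locally uniformly to a weak solution.

\begin{lem}\label{lem:local}
Let $w^0\in C([0,T];\E(\R))$ be a solution, let $O$ be a bounded interval, and let $M,\delta>0$. If $d$ is large enough, then every weak solution $w$ on $(-d,d)\times[0,T]$ with $\sup_t\|w(t)\|_{\E(-d,d)}\le M$ and $w(0)=w^0(0)$ on $(-d,d)$ satisfies $\sup_t\|u(t)-u^0(t)\|_{L^2(O)}\le\delta$.
\end{lem}

\begin{proof}
Otherwise, letting $d\to\infty$, compactness gives a weak solution $w\ne w^0$ on $\R\times[0,T]$ with $w(0)=w^0(0)$. For both solutions the nonlinearity lies in $L^\infty_t(H^1\times L^2)$, so both belong to $\X^{0,1}$. Lemma \ref{lem:Xsb} with $k=0$, applied to the difference on short intervals, gives $w=w^0$.
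\end{proof}

Our approximate solutions have the form $W=(U,V)$, with
\begin{align}\label{ansatz}
U=\eps\sum_m a_m(\eps x,\eps t)e_m,\qquad V=\frac{2\eps}\alpha\Re\sum_m ib_m(\eps x,\eps t)f_m.
\end{align}
In the variables $(X,\tau)=(\eps x,\eps t)$, the amplitude system is
\begin{align}\label{amp}
\begin{cases}
(\partial_\tau-2K_m\partial_X)a_m=b_{m-1}a_{m-1}-\overline{b_m}a_{m+1},\\
(\partial_\tau-3m^2\partial_X)b_m=-\alpha\gamma m\,a_{m+1}\overline{a_m},
\end{cases}\qquad m\ge1,
\end{align}
where terms with index $0$ are omitted. Its linearization is
\begin{align}\label{lin}
\begin{cases}
(\partial_\tau-2K_m\partial_X)A_m=b_{m-1}A_{m-1}-\overline{b_m}A_{m+1}+B_{m-1}a_{m-1}-\overline{B_m}a_{m+1},\\
(\partial_\tau-3m^2\partial_X)B_m=-\alpha\gamma m\,(A_{m+1}\overline{a_m}+a_{m+1}\overline{A_m}).
\end{cases}
\end{align}

\begin{definition}\label{def:profile}
A family $(a_m,b_m)$ of smooth compactly supported functions on $\R\times[0,\tau_*]$ is a $\Lambda$-stable profile if:

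(i) $\tau_*\le\Lambda$, and $a_m=b_m=0$ unless $2\le m\le\Lambda$;

(ii) $a_m,b_m,\partial_\tau a_m,\partial_\tau b_m$ are bounded by $\Lambda$ in $L^\infty_\tau H^{20}_X$;

(iii) solutions of \eqref{lin} satisfy $\|(A,B)(\tau)\|\le\Lambda\|(A,B)(\tau')\|$ for $0\le\tau'\le\tau\le\tau_*$.

\noindent Its defect is the largest $L^\infty_\tau H^1_X$ norm of the errors with which it satisfies the equations \eqref{amp}.
\end{definition}

By Gronwall's inequality, any finite smooth compactly supported family with $a_1=b_1=0$ is $\Lambda$-stable for some $\Lambda$.

\section{Main estimates}\label{sec:est}

\subsection{The approximation estimate}

\begin{prop}\label{prop:approx}
There are an absolute constant $C_1$ and a constant $\Lambda_0(\alpha,\beta,\gamma)$ with the following property. Let $\Lambda\ge\Lambda_0$ and $0<\eps\le\Lambda^{-C_1}$, and let $(a,b)$ be a $\Lambda$-stable profile with defect at most $\eps$. Then the solution $w$ on $\R$ with $w(0)=W(0)$ exists on $[0,\tau_*/\eps]$, and on this interval
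\[
\|w(t)-W(t)\|_\E\le\eps,\qquad \|\Pi_mu(t)\|\ge\eps^{1/2}\|a_m(\eps t)\|-\eps .
\]
\end{prop}

We call such a solution a \emph{block}. Its data are smooth and compactly supported.

\subsection{Cascade estimates}
The first cascade is driven by strong long waves, and exists for both signs of $\alpha\gamma$.

\begin{prop}\label{prop:driven}
There is an absolute constant $C_2$ with the following property. Fix $\lambda,\sigma\in(0,1)$ and $N>0$. For a large integer $n$ set
\[
n_0=\lceil n^\lambda\rceil,\qquad\mu=n_0^{4-\sigma},\qquad\ell=(\log n)^2,\qquad\tau_m=\sum_{n_0\le j<m}\frac{\ell}{2j^3}.
\]
Then there is an $n^{C_2}$-stable profile on $[0,\tau_n]$, with defect at most $n^{-N}$, such that:

(i) At $\tau=0$ only $a_{n_0}$ and $b_m$, $n_0\le m<n$, are nonzero. The supports of the $b_m(0)$ are at mutual distance at least $1/n$, and for all $j\ge0$,
\[
\|\partial_X^ja_{n_0}(0)\|^2\lesssim_j n^{2j}\mu,\qquad\|\partial_X^jb_m(0)\|^2\lesssim_j n^{2j+5}.
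\]

(ii) For $\tau_m\le\tau\le\tau_{m+1}$ we have $\|a_m(\tau)\|^2+\|a_{m+1}(\tau)\|^2\ge\mu/2$.
\end{prop}

The second cascade starts at a fixed frequency and needs only weak long waves.

\begin{prop}\label{prop:spont}
Let $\alpha\gamma<0$, $n\ge3$ and $0<\delta<\frac12$. There are $\mu,\tau_*>0$ and a smooth compactly supported solution of \eqref{amp} on $[0,\tau_*]$, with indices $2\le m\le n$, such that $a_m(0)=0$ for $m\ne2$ and
\[
\|a_2(0)\|^2=\mu,\qquad\sum_m\|b_m(0)\|^2\le\delta\mu,\qquad\|a_n(\tau_*)\|^2\ge\mu/4 .
\]
\end{prop}

\section{Proof of the main results}\label{sec:main}

\subsection{Superposition of blocks}

\begin{lem}\label{lem:glue}
Let $w_*\in\D^{1,1}$ have bounded support, and let $\Psi$ be a locally bounded function on $[0,\infty)$. Let $w^j$ be a finite or infinite sequence of blocks, with parameters $\eps_j$, profiles $(a^j,b^j)$ and time intervals $[0,T_j]$, such that $\sum\|w^j(0)\|_\E^2<\infty$. There are translates $w^j(\cdot-x_j,0)$, supported in $\R^+$, such that $w_0=w_*+\sum_jw^j(\cdot-x_j,0)$ has the following properties for all finite $s,k\ge1$. First,
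\begin{align}\label{glue1}
\|w_0-w_*\|_{H^s\times H^k}^2\lesssim\sum_j\|w^j(0)\|_{H^s\times H^k}^2.
\end{align}
Second, every global weak solution with data $w_0$ and $\|w(t)\|_\E\le\Psi(t)$ satisfies
\begin{align}\label{glue2}
\|u(t)\|_{H^s(\Omega)}^2\gtrsim\sum_{j:\,T_j\ge t}\ \sup_{m\ge2}\ m^{4s}\Big(\eps_j^{1/2}\|a^j_m(\eps_jt)\|-2\eps_j\Big)_+^2.
\end{align}
The implicit constants depend only on $s$ and $k$.
\end{lem}

\begin{proof}
Choose a bounded interval $O_j$ which contains the support of $w^j(0)$ and satisfies $\|u^j(t)\|_{L^2(\R\setminus O_j)}\le\eps_j/2$ for $t\le T_j$. Let $O_j'$ be its unit neighborhood. Apply Lemma \ref{lem:local} to $w^j$ and $O_j'$, with $M=\sup_{[0,T_j]}\Psi$ and $\delta=\eps_j/2$, to get $d_j$ with $O_j'\subset(-d_j,d_j)$. Choose the $x_j$ so that the intervals $x_j+(-d_j,d_j)$ are disjoint, lie in $\R^+$ and avoid the support of $w_*$.

Let $0\le\chi_j\le1$ be cutoffs with uniformly bounded derivatives, equal to $1$ on $x_j+O_j$ and supported in $x_j+O_j'$. Then \eqref{glue1} follows from \eqref{loc}. For $t\le T_j$ we have $\|\chi_ju(t)-u^j(\cdot-x_j,t)\|\le\eps_j$. Since $\|g\|_{H^s}\gtrsim m^{2s}\|\Pi_mg\|$, \eqref{glue2} follows from Proposition \ref{prop:approx} and \eqref{loc}.
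\end{proof}

Data of bounded support are dense in every $\D^{s,k}$.

\subsection{Proof of Theorem \ref{thm:growth}}
Let $C_0=C_1C_2+10$ and $N=2k+C_0$. For small $\sigma>0$ put
\[
\lambda=\frac{2k+6}{4s+4-\sigma}<1 .
\]
As $\sigma\to0$ we have $1-\lambda\to\frac{2s-k-1}{2s+2}$. By \eqref{theta} we can fix $\sigma$ and $\theta'$ with $\theta<\theta'<(2s-1)(1-\lambda)/N$.

For each large power of two $n$, take the profile of Proposition \ref{prop:driven} with defect at most $n^{-N-2}$. Set $G=n/n_0$. We have
\[
\mu n_0^{4s}\approx n^{2k+6},\qquad\tau_n\approx\ell n_0^{-2},\qquad\tau_n-\tau_{n/2}\approx G^{-2}\tau_n .
\]
Given $T\in[n^N,(2n)^N]$, let $\eps=\tau_n/T$. Then $n^{-N-2}\le\eps\le n^{-N}$, so Proposition \ref{prop:approx} gives a block on $[0,T]$. By Proposition \ref{prop:driven}(i) and \eqref{loc},
\begin{align}\label{cost}
\|W(0)\|_{H^s\times H^k}^2\lesssim\eps\mu n_0^{4s}+\eps\sum_{m<n}m^{2k}n^5\lesssim\eps n^{2k+6}.
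\end{align}
If $c>0$ is small and $t\in[(1-cG^{-2})T,T]$, then $\eps t\ge\tau_{n/2}$. By Proposition \ref{prop:driven}(ii), at such times the contribution of this block to the sum in \eqref{glue2} is
\begin{align}\label{gain}
\gtrsim\eps\mu n^{4s}\approx\eps n^{2k+6}G^{4s}.
\end{align}

Choose $O(G^2)$ values of $T$ for which these time intervals cover $[n^N,(2n)^N]$. For each of them take
\[
\Big\lceil\big(\eps n^{2k+6}G^2\log^2n\big)^{-1}\Big\rceil
\]
copies of the block. The number being rounded is at least $1$, because $N\ge2k+10$. By \eqref{cost}, the squared norms of the data of all these blocks add up to $O((\log n)^{-2})$, which is summable over powers of two.

Fix $w_*\in\D^{s,k}$ of bounded support and a function $\Psi$. Apply Lemma \ref{lem:glue} to all the blocks with $n\ge n_1$. If $n_1$ is large, then $w_0$ is as close to $w_*$ in $\D^{s,k}$ as we wish. By \eqref{gain}, every global weak solution with data $w_0$ and $\|w(t)\|_\E\le\Psi(t)$ satisfies
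\begin{align}\label{lower}
\|u(t)\|_{H^s}\ge\frac{cG^{2s-1}}{\log n}\ge t^{\theta'}\qquad\text{for }n^N\le t\le(2n)^N,\quad n\ge n_1 .
\end{align}
These intervals cover all large times. Part (i) follows by taking for $\Psi$ a constant for which \eqref{apriori} holds on a neighborhood of $w_*$.

For (ii), let $F_M$ be the set of data which admit a global weak solution with $\|u(t)\|_{H^s}+\|v(t)\|_{H^1}\le M(1+t)^\theta$. It is closed, by compactness of weak solutions and weak lower semicontinuity of norms. Taking $\Psi=M(1+t)^\theta$, we see from \eqref{lower} that $w_0\notin F_M$. So each $F_M$ has empty interior, and $\bigcup_{M\in\mathbb N}F_M$ is meagre. \qed

\subsection{Proof of Theorem \ref{thm:blowup}}
Let $F_M\subset\D^{s,k}$ now be the set of data which admit a global weak solution with $\sup_t\|w(t)\|_\E\le M$. Again it is closed. Suppose that it has an interior point $w_*$, which we may take to have bounded support. Then there are an integer $l\ge1$ and $\rho>0$ such that $w_*+g\in F_M$ for every pair $g\in C_c^\infty(\R^+)$, with real second component, for which $\|g\|_{H^l\times H^l}\le\rho$.

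Take the solution of Proposition \ref{prop:spont} with $\delta=n^{-2l-1}$. It is a stable profile with defect zero, so it defines a block for every small $\eps$. For $\eps$ small depending on the profile,
\[
\|W(0)\|_{H^l\times H^l}^2\lesssim\eps\mu+\eps n^{2l}\Big(\sum_m\|b_m(0)\|\Big)^2\lesssim\eps\mu,
\]
with constants independent of $n$. Apply Lemma \ref{lem:glue} with $\Psi=M$ to $\lfloor c\rho^2/(\eps\mu)\rfloor$ copies of this block, where $c>0$ is small and independent of $n$. By \eqref{glue1}, $w_0\in F_M$. By \eqref{glue2} at $t=\tau_*/\eps$,
\[
M^2\ge\|u(t)\|_{H^1}^2\gtrsim\rho^2n^4 .
\]
This is false for large $n$. Hence every $F_M$ is nowhere dense. The last assertion of the theorem follows because, by the local theory \cite{CL,CC1,CST}, a maximal solution which is bounded in $\E$ is global. \qed

\section{Proof of the approximation estimate}\label{sec:approx}

In this section $A\preceq B$ means $A\le\Lambda^CB$ with an absolute constant $C$. By taking $C_1$ large, we can absorb such a factor into any fixed positive power of $\eps$.

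For a pair $Z=(Z_1,Z_2)$, the $o$-th component of $2\Q(W,Z)$, $o=1,2$, is a sum of $O(\Lambda)$ terms
\begin{align}\label{term}
\eps\,\partial_x^{o-1}\big[c(\eps x,\eps t)e^{i(jx+lt)}Z_\iota\big],
\end{align}
together with their complex conjugates when $o=2$. Here $c$ is a constant multiple of an amplitude or of its conjugate. Let $\phi_1(\xi)=-\xi^2$ and $\phi_2(\xi)=\xi^3$. The resonance function of \eqref{term} is $\Phi(\xi)=\phi_\iota(\xi)+l-\phi_o(\xi+j)$, where $\xi$ is the frequency of $Z_\iota$. The complete list is
\begin{align}\label{table}
\begin{array}{c|c|c}
o&\text{term}&\Phi(\xi)\\ \hline
1&b_mf_mZ_1&-2m(\xi+K_m)\\
1&\overline{b_mf_m}Z_1&2m(\xi+K_{m+1})\\
1&a_me_mZ_2&\xi(\xi+m)(\xi-m+1)\\
2&\overline{a_me_m}Z_1&-(\xi+K_{m-1})(\xi+K_m)(\xi+K_{m+1})\\
2&b_mf_mZ_2&3m\xi(\xi-m).
\end{array}
\end{align}
Since $m\ge2$, the zeros of each $\Phi$ are distinct integers.

\medskip\noindent\textit{Step 1: The error equation.}
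Insert $W$ into the system. The terms of order $\eps^3$ and higher are $\preceq\eps^{5/2}$ in $\E$. These include the terms with carrier frequency zero in the second equation, because of the derivative. By \eqref{table}, the resonant terms of order $\eps^2$ are exactly those in \eqref{amp}, so their sum is $\preceq\eps^{5/2}$ by the assumption on the defect.

Each remaining term has the form $\eps^2c(\eps x,\eps t)e^{i(jx+lt)}$, where $l-\phi_o(j)$ is a nonzero integer. Divide it by $-i(l-\phi_o(j))$, and let $W_1$ be the sum of the resulting terms. Then $W+W_1$ solves the system with an error $\mathcal R$ such that $\|\mathcal R(t)\|_\E\preceq\eps^{5/2}$.

Define $W^\flat$ by \eqref{ansatz}, with the amplitudes projected onto $X$-frequencies of size at most $\eps^{-1/6}$. This changes the amplitudes and their $\tau$-derivatives by at most $\eps^2\Lambda$ in $H^8$. Let $W_2=W_1+W-W^\flat$. On intervals $I$ of length at most $1$, Lemma \ref{lem:Xsb} gives
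\[
\|W^\flat\|_{\X^{1,b}(I)}\preceq\eps^{1/2},\qquad\|W_1\|_{\X^{1,b}(I)}+\|W_2\|_{\X^{1,b}(I)}\preceq\eps^{3/2}.
\]
The error $Z=w-W-W_1$ satisfies $\|Z(0)\|_\E\preceq\eps^{3/2}$ and
\begin{align}\label{Zeq}
(\partial_t-\LL)Z=2\Q(W^\flat,Z)+F,\qquad F=\Q(2W_2+Z,Z)+\mathcal C(w)-\mathcal C(w-Z)-\mathcal R .
\end{align}

Suppose that $w$ exists on $[0,T]$, with $T\le\tau_*/\eps$, and that
\[
\rho:=\eps^{3/2}+\sup_{[0,T]}\|Z\|_\E\le\eps^{4/3}.
\]
We will prove that
\begin{align}\label{goal}
\rho\preceq\rho':=\eps^{1/3}\rho+\eps^{3/2}.
\end{align}
This gives $\rho\preceq\eps^{3/2}$, and by continuity we may then take $T=\tau_*/\eps$. The proposition follows, since also $\|\Pi_mU-\eps a_me_m\|\preceq\eps^{3/2}$.

On intervals $I\subset[0,T]$ of length at most $1$, the small data theory gives $\|w\|_{\X^{1,b}(I)}\preceq\eps^{1/2}$. The cubic difference in $F$ is $\preceq\eps^2\rho$ in $\E$, since $\|W+W_1\|_{W^{1,\infty}}\preceq\eps$. Lemma \ref{lem:Xsb}, applied to \eqref{Zeq}, now gives $\|Z\|_{\X^{1,b}(I)}\lesssim\rho$, and then $\|F\|_{\X^{1,b'}(I)}\preceq\eps\rho'$. Directly from \eqref{Zeq} we also have
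\begin{align}\label{dtZ}
\|(\partial_t-\LL)Z(t)\|\preceq\eps\rho .
\end{align}
Call a forcing term $g$ \emph{negligible} if $\|\int_0^te^{(t-t')\LL}g(t')dt'\|_\E\preceq\rho'$ for $t\le T$. Summing over unit intervals, we see that $F$ is negligible.

\medskip\noindent\textit{Step 2: Nonresonant terms.}
Let $\omega=\eps^{2/3}$. Consider a term \eqref{term} of $2\Q(W^\flat,Z)$, with $Z_\iota$ replaced by $\psi(D)Z_\iota$. We claim that it is negligible if $|\psi|\le1$ and $\psi$ vanishes within distance $\omega$ of the zeros of $\Phi$.

Write $c$ as a superposition of the waves $\hat c(\eta,\eps t)e^{i\eps\eta x}$, where $|\eps\eta|\le\eps^{5/6}$. Both $\hat c$ and $\partial_\tau\hat c$ are $\preceq1$ in $L^\infty_\tau L^1_\eta$. For fixed $\eta$, the Fourier transform of the Duhamel integral at the frequency $\xi+j+\eps\eta$ is, up to a unimodular factor,
\[
\eps(\xi+j+\eps\eta)^{o-1}\psi(\xi)\int_0^te^{it'\Phi_\eta(\xi)}\,\hat c(\eta,\eps t')\,\big[e^{-it'\phi_\iota(\xi)}\widehat{Z_\iota}(\xi,t')\big]dt',
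\]
where $\Phi_\eta(\xi)=\phi_\iota(\xi)+l-\phi_o(\xi+j+\eps\eta)$. By \eqref{table}, $\omega\langle\xi\rangle^o\preceq|\Phi(\xi)|$ on the support of $\psi$. Also $|\Phi_\eta-\Phi|\preceq\eps^{5/6}\langle\xi\rangle^o$. Hence $\omega\langle\xi\rangle^o\preceq|\Phi_\eta(\xi)|$ there.

Integrate by parts in $t'$. The factor $1/\Phi_\eta$ gains $o$ derivatives, so by \eqref{dtZ} the $H^1$ norm of the Duhamel integral is
\[
\preceq\frac\eps\omega(\rho+T\eps\rho)\preceq\eps^{1/3}\rho .
\]
This proves the claim.

\medskip\noindent\textit{Step 3: Reduction to the resonant frequencies.}
Let $\chi\in C_c^\infty(-2,2)$ be even, with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. Put $\Gamma_j=\chi((D-j)/\omega)$. The second component of $\Q$ is a derivative, so \eqref{Zeq} gives $\|\Gamma_0Z_2\|\preceq T\omega\eps\rho+\rho'\preceq\rho'$. Thus the terms \eqref{term} with input $\Gamma_0Z_2$ are negligible.

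For $1\le m\le\Lambda+1$ define $A_m$ and $B_m$ by
\[
\Gamma_{-K_m}Z_1=\eps^{1/2}A_m(\eps x,\eps t)e_m,\qquad\Gamma_{-m}Z_2=\eps^{1/2}\frac i\alpha B_m(\eps x,\eps t)f_m .
\]
Since $Z_2$ is real, $\Gamma_mZ_2=\overline{\Gamma_{-m}Z_2}$. These frequency windows contain all the remaining zeros in \eqref{table}. Step 2 and Duhamel's formula therefore give
\begin{align}\label{reduce}
\rho\preceq\sup_{\tau\le\eps T}\|(A,B)(\tau)\|+\rho'.
\end{align}

\medskip\noindent\textit{Step 4: The resonant frequencies.}
Apply $\Gamma_{j_0}$ to \eqref{Zeq}, with $j_0=-K_m$ in the first component and $j_0=-m$ in the second. The commutator of $\Gamma_{j_0}$ with $c(\eps x,\eps t)$ has norm $\preceq\eps/\omega$ on $L^2$. So, up to negligible terms, each term \eqref{term} is replaced by the same term with input $\Gamma_{j_0-j}Z_\iota$. This is negligible by Step 2 unless the integer $j_0-j$ is a zero of $\Phi$. It is also negligible if the input is $\Gamma_0Z_2$. By \eqref{table}, the surviving terms are precisely those which appear in \eqref{lin}.

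Subtract from each localized component the free evolution of its data and the Duhamel integrals of the negligible terms. This gives amplitudes $(A',B')$ which vanish at $\tau=0$ and differ from $(A,B)$ by $\preceq\rho'$. All the functions involved have $x$-frequencies within $3\omega$ of their carrier. Hence $(A',B')$ solves \eqref{lin} with a forcing made of the following terms:
\begin{itemize}
\item the coupling terms applied to $(A,B)-(A',B')$, which are $\preceq\rho'$;
\item the remainder in the first order expansion of $\phi_o$ at the carrier, which is $\preceq\eps^{-1}\omega^2\rho$;
\item the errors from replacing $\partial_x$ by $-im$ in the coupling and from undoing the projection of the amplitudes, which are $\preceq\omega\rho$.
\end{itemize}
Each of them is $\preceq\rho'$ in $L^\infty_\tau L^2_X$. By Definition \ref{def:profile}(iii), $\|(A',B')\|\preceq\rho'$. Together with \eqref{reduce}, this proves \eqref{goal}. \qed

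\section{Proofs of cascade estimates}\label{sec:casc}

\subsection{A single triad}
Suppose that only $a_m,a_{m+1},b_m$ are nonzero. Given $\mu>0$, set
\begin{equation}\label{change}
\begin{gathered}
y=2m(X+3m^2\tau),\qquad z=2m\big(X+(m^2+\tfrac12)\tau\big),\qquad\nu=\frac1{2m},\qquad\kappa=\frac{\alpha\gamma\mu}{2m^2(4m^2-1)},\\
a_m=\sqrt{\mu(2m-1)}\,p,\qquad a_{m+1}=\sqrt{\mu(2m+1)}\,q,\qquad b_m=2m^2\sqrt{4m^2-1}\,r.
\end{gathered}
\end{equation}
Then
\begin{align}\label{char}
z-\nu y=(2m-1)(X+2K_m\tau),\qquad z+\nu y=(2m+1)(X+2K_{m+1}\tau),
\end{align}
and \eqref{amp} becomes
\begin{align}\label{triad}
(\partial_y+\nu\partial_z)p=-\bar rq,\qquad(\partial_y-\nu\partial_z)q=rp,\qquad r=h(y)-\kappa\int_z^\infty q\bar p\,dz'.
\end{align}
Here $h$ is the long wave which comes in from the right. We always take it real. We regard \eqref{triad} as an evolution equation in $y$. It conserves $\|p\|^2+\|q\|^2$, and its nonlinearity is Lipschitz on bounded sets of $L^2_z$.

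If $\nu$ is replaced by $0$, the solution with data $(p_0,0)$ is
\begin{align}\label{explicit}
(p,q)=p_0(z)\,(\cos\Theta,\sin\Theta)\Big(y,\kappa\int_z^\infty|p_0|^2\Big),
\end{align}
where $\Theta(y,\zeta)$ is the smooth solution, with zero initial value, of
\begin{align}\label{SG}
\partial_y\Theta=h(y)-\int_0^\zeta\sin\Theta\cos\Theta\,d\zeta'.
\end{align}
The linearization of \eqref{triad} at real functions $(p,q,r)$, with $h$ fixed, is
\begin{align}\label{lintriad}
(\partial_y+\nu\partial_z)P=-rQ-\bar Rq,\qquad(\partial_y-\nu\partial_z)Q=rP+Rp,\qquad R=-\kappa\int_z^\infty(pQ+q\bar P)\,dz'.
\end{align}

From now on we fix a real $\varphi\in C_c^\infty(-1,1)$ with $\|\varphi\|=1$.

\begin{lem}\label{lem:pulse}
Let $J\ge1$. There are a real $h\in C_c^\infty(-1,1)$ and, for small $|\nu|+|\kappa|$, real functions $p,q,r$, smooth in $(y,z,\nu,\kappa)$, such that:

(i) $(p,q,r)=(\varphi(z-\nu(y+1)),0,0)$ for $y\le-1$, and $(p,q,r)=(0,\varphi(z+\nu(y-1)),0)$ for $y\ge1$. For $|y|\le1$, $p$ and $q$ are supported in $|z|\le2$.

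(ii) The third equation in \eqref{triad} holds exactly. The first two hold with errors which are $O((|\nu|+|\kappa|)^{J+1})$ in every $C^j$ norm.

(iii) The solution of \eqref{lintriad} with data $(P_0,0)$ at $y=-1$ satisfies
\[
\|Q(1,\cdot)\|\le\big(1+C|\kappa\nu|+C|\kappa|^J\big)\|P_0\|.
\]
\end{lem}

\begin{proof}
Take $\vartheta$ from Lemma \ref{lem:curve} and let $h=\vartheta'$. For real solutions, the substitution $p+iq=e^{i\vartheta(y)}\psi$ turns \eqref{triad} into
\begin{align}\label{psi}
\partial_y\psi=-\nu e^{-2i\vartheta}\partial_z\bar\psi-\frac{i\kappa}2\psi\int_z^\infty\Im(e^{2i\vartheta}\psi^2)\,dz'.
\end{align}
The right side has the form $\cos(2\vartheta)F_1(\psi)+\sin(2\vartheta)F_2(\psi)$, where $F_1,F_2$ are polynomial operators which are linear in $(\nu,\kappa)$ and independent of $y$.

Let $\sum\psi_j$ be the formal solution with value $\varphi$ at $y=-1$, where $\psi_j$ is homogeneous of degree $j$ in $(\nu,\kappa)$. A product of iterated integrals is a sum of iterated integrals of the same total order. By induction, $\psi_j$ is therefore a linear combination of iterated integrals of order $j$ of $(\cos2\vartheta,\sin2\vartheta)$ over $[-1,y]$. The coefficients are smooth functions of $z$ supported in $\operatorname{supp}\varphi$. Lemma \ref{lem:curve} gives
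\begin{align}\label{vanish}
\psi_j(1,\cdot)=0,\qquad1\le j\le J.
\end{align}

Near $y=-1$ we have $e^{i\vartheta}=1$, and $\varphi(z-\nu(y+1))$ solves \eqref{psi} exactly. Near $y=1$ we have $e^{i\vartheta}=i$, and $\varphi(z+\nu(y-1))$ solves it exactly. By uniqueness of formal solutions and \eqref{vanish}, both agree with $\sum_{j\le J}\psi_j$ to order $J$. We join the three functions by a fixed partition of unity in $y$, and define $r$ by the third equation of \eqref{triad}. This proves (i) and (ii).

For (iii), let $\|P_0\|=1$ and $d=|\nu|+|\kappa|^{J+1}$. Let $(p^0,q^0,r^0)$ be the exact solution \eqref{explicit} with $p_0=\varphi$. On $|y|\le1$ it differs from $(p,q,r)$ by $O(d)$ in $C^1$. Let $(P^0,Q^0,R^0)$ solve \eqref{lintriad} at this exact solution, with $\nu=0$ and the same data.

By \eqref{vanish} with $\nu=0$, we have $e^{i\Theta(1,\zeta)}=i+O(|\zeta|^{J+1})$. Hence $\partial_\zeta\Theta(1,\zeta)=O(|\zeta|^J)$. Differentiating \eqref{explicit} with respect to $p_0$, we obtain
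\begin{align}\label{nuzero}
\|(P^0,Q^0)(1,\cdot)\|\le1+C|\kappa|^J.
\end{align}

We now compare the two linearized solutions. Both are bounded in $L^2$ by Gronwall's inequality. The operator $\int_z^\infty$ maps $H^{-1}$ distributions supported in $[-2,2]$ boundedly into $L^2(-3,3)$. So the linearized equation with $\nu=0$ has a bounded generator on $H^{-1}$. Treating $\nu\partial_z(P,Q)$ and the difference of the coefficients as a forcing, we get
\[
\|(P,Q)-(P^0,Q^0)\|_{H^{-1}}\lesssim d,\qquad\|R-R^0\|_{L^2(-3,3)}\lesssim|\kappa|d,\qquad\|R^0\|_{H^1(-3,3)}\lesssim|\kappa|.
\]
Both solutions satisfy the identity
\[
\frac d{dy}\|(P,Q)\|^2=2\Re\int\bar R\,(pQ-q\bar P)\,dz .
\]
Writing $R=(R-R^0)+R^0$, we see from the three bounds that the two right sides differ by $O(|\kappa|d)$. With \eqref{nuzero} this proves (iii).
\end{proof}

\subsection{Proof of Proposition \ref{prop:driven}}
We fix a large $J=J(\lambda,\sigma,N)$. Multiplicative constants may depend on $J$, but the exponent in $n^C$ is always absolute. For $n_0\le m<n$, the parameters in \eqref{change} satisfy $\nu+|\kappa|\lesssim n_0^{-\sigma}$.

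\medskip\noindent\textit{Step 1: The profile.}
Let $I_m=[\tau_m,\tau_{m+1}]$. For the $m$-th step we use the coordinates \eqref{change}, translated in $\tau$ so that $y=z$ at the midpoint of $I_m$. By \eqref{char}, we can choose the translations in $X$ successively so that the function $z+\nu(y-1)$ of step $m$ equals the function $z-\nu(y+1)$ of step $m+1$. We thus have functions $z_{n_0},\dots,z_n$ such that, in the coordinates of step $m$,
\[
z_m=z-\nu(y+1),\qquad z_{m+1}=z+\nu(y-1).
\]
The function $z_m$ is constant along the characteristics of $a_m$.

The difference $z-y$ is a decreasing affine function of $\tau$, equal to $\pm\ell(1-\nu^2)$ at the endpoints of $I_m$. Hence
\begin{equation}\label{geom}
\begin{aligned}
&z_m,\ z_{m+1}>\ell/2&&\text{if }\tau\le\tau_m\text{ and }y\ge-1,\\
&z_m,\ z_{m+1}<-\ell/2&&\text{if }\tau\ge\tau_{m+1}\text{ and }y\le1.
\end{aligned}
\end{equation}
Moreover $z_{m+1}-z_m=2\nu y$. So, within a bounded number of steps from $I_m$,
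\begin{align}\label{geom2}
|z_{m+1}-z_m|\lesssim\ell/n_0=o(1)\qquad\text{wherever }\min(|z_m|,|z_{m+1}|)\le\ell .
\end{align}

Take $(p,q,r)$ from Lemma \ref{lem:pulse}. On $I_m$ define $a_m$ and $a_{m+1}$ by \eqref{change}, and let all other $a_j$ vanish. Define $b_m$ by \eqref{change} for all $\tau\in[0,\tau_n]$. By \eqref{geom}, near $\tau_m$ the definitions on $I_{m-1}$ and $I_m$ both give the single short wave $a_m=\sqrt{\mu(2m-1)}\varphi(z_m)$. So the profile is smooth. On $I_m$ the short waves are supported in $|z_m|\le3$. Since $b_m$ is supported in $|y|\le1$, \eqref{geom} also gives
\begin{align}\label{off}
b_m=0\quad\text{where }\min(|z_m|,|z_{m+1}|)\le\ell/2,\qquad\text{for }\tau\notin I_m .
\end{align}

Thus only the $m$-th triad interacts on $I_m$. The defect is $O(n^Cn_0^{-\sigma J})$, which is at most $n^{-N}$ if $J$ is large. Properties (i) and (ii) of Definition \ref{def:profile} hold with $\Lambda=n^C$. The system \eqref{amp} conserves $\sum\|a_j\|^2$, so part (ii) of the proposition follows from the smallness of the defect. The norm bounds in part (i) follow from \eqref{change}, since $r=h(y)$ for $\tau\le\tau_m$. Finally, at time $\tau_{m+1}$ the strip $|y|\le1$ of step $m+1$ lies to the right of that of step $m$, at distance at least $\ell/(2m+1)$, by \eqref{geom}. This distance is larger at earlier times, which gives the separation of the supports.

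\medskip\noindent\textit{Step 2: Reduction of the stability estimate.}
The transport terms in \eqref{lin}, together with the terms containing $b$, generate a unitary propagator $\mathcal U$. Let $\mathcal K(\tau)$ be the operator formed by the terms containing $a$. Its norm is at most $n^C$. The propagator $\mathcal P$ of \eqref{lin} satisfies
\[
\mathcal P(\tau,\tau'')=\mathcal U(\tau,\tau'')+\int_{\tau''}^\tau\mathcal P(\tau,\tau')\mathcal K(\tau')\mathcal U(\tau',\tau'')\,d\tau'.
\]
It is therefore enough to bound solutions whose data, at a time $\tau'\in I_m$, lie in the range of $\mathcal K(\tau')$. Such data are supported in $|z_m|\le3$, and only $A_{m-1},\dots,A_{m+2}$ and $B_{m-1},B_m,B_{m+1}$ can be nonzero. We may assume that they are smooth and of size $1$ in the norm given by
\[
\|(A,B)\|_*^2=\sum_j\big(\|A_j\|^2+j^{-1}\|B_j\|^2\big).
\]

Consider the reduced system obtained from \eqref{lin} by replacing each $b_j$ by $\mathbf 1_{I_j}b_j$. We will show that its solution satisfies
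\begin{align}\label{claim}
\|(A,B)\|_*\lesssim n^{1/2},\qquad\operatorname{supp}A_j\subset\{|z_j|\le5+\log n\}\quad(n_0\le j\le n).
\end{align}
By \eqref{off} the omitted terms then vanish. So this solution also solves \eqref{lin}, and Definition \ref{def:profile}(iii) holds with $\Lambda=n^C$.

\medskip\noindent\textit{Step 3: Proof of \eqref{claim}.}
On $I_j$ the reduced system splits into the three closed subsystems
\[
(A_{j-1},B_{j-1}),\qquad(A_j,A_{j+1},B_j),\qquad(A_{j+2},B_{j+1}),
\]
and all other components are transported freely. The terms containing $b$ are skew-adjoint, and
\[
j^{1/2}\|a\|_{L^\infty(\R\times I_j)}|I_j|\lesssim\mu^{1/2}\ell j^{-2}=o(1).
\]
Hence the $*$-norm of each subsystem at most doubles on $I_j$. The terms containing $a$ are supported in $|z_j|\le3$. By finite speed of propagation and \eqref{geom2}, a support condition $|z_i|\le\varrho$ on the components $A_i$ of a subsystem, with $3\le\varrho\le\ell/2$, deteriorates by only $o(1)$ during one step.

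These bounds suffice up to time $\tau_{m+2}$, and in particular if $m+2\ge n$. They give $\|A_{m+2}(\tau_{m+2})\|\le4$, with support in $|z_{m+2}|\le4$.

Now let $j\ge m+2$. The pair $(A_{j+1},B_j)$ vanishes at $\tau'$, and solves a closed homogeneous system until $\tau_j$. So it vanishes at $\tau_j$. Write $A_j(\tau_j)=\sqrt{\mu(2j-1)}P_0(z_j)$, and assume that $P_0$ is supported in $[-\varrho_j,\varrho_j]$ with $4\le\varrho_j\le4+\log n$. In the coordinates of step $j$, solve \eqref{lintriad} for all $y$, with data $(P_0,0)$ at $y=-1$. For $y\le-1$ the solution is $(P_0(z_j),0,0)$. For $y\ge-1$ it vanishes where $z_j>\varrho_j$. By \eqref{geom}, after the scaling \eqref{change} it has the same values on $\tau=\tau_j$ as $(A_j,A_{j+1},B_j)$. The two therefore coincide on $I_j$.

At $y=1$ the function $Q$ is supported in $|z|\le\varrho_j+2\nu$. For $y\ge1$ we have $p=r=0$, so $Q=Q(1,z_{j+1})$. Using \eqref{geom} and Lemma \ref{lem:pulse}(iii), we conclude that
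\[
\|A_{j+1}(\tau_{j+1})\|\le\big(1+C\mu j^{-5}+Cn_0^{-\sigma J}\big)\|A_j(\tau_j)\|,
\]
and that we may take $\varrho_{j+1}=\varrho_j+1/j$. If $\lambda\sigma J\ge1$, the product of these factors is bounded. By induction, $\|A_j(\tau_j)\|\lesssim1$ and $\varrho_j\le4+\log n$ for all $j\ge m+2$.

Finally, the data of the middle subsystem on $I_j$ consist of $A_j(\tau_j)$ alone. The pair $(A_j,B_j)$ which it leaves behind at most doubles on $I_{j+1}$, and is free afterwards. So every component is $O(1)$ in the $*$-norm, and the supports are as claimed. This proves \eqref{claim}. \qed

\subsection{Proof of Proposition \ref{prop:spont}}
We work with the components $a_2,\dots,a_n$ and $b_2,\dots,b_{n-1}$, which form a closed subsystem of \eqref{amp}. Two free waves with different velocities satisfy $\|FG\|_{L^2_{X,\tau}}\lesssim\|F(0)\|\|G(0)\|$. By Duhamel's formula and a contraction argument, the subsystem is locally well-posed in $L^2$, on a time interval which depends only on $n$ and the size of the data. Smoothness and compactness of the support persist. The quantities
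\[
\sum_j\|a_j\|^2\qquad\text{and}\qquad\|b_m\|^2+\alpha\gamma m\sum_{j>m}\|a_j\|^2
\]
are conserved. Hence the flow is global, and it is Lipschitz on bounded sets of $L^2$, uniformly on bounded time intervals.

We first treat one step. Write $H(\phi)=\|\phi'\|^2+\|\phi\|_{L^4}^4$.

\begin{lem}\label{lem:step}
Let $\alpha\gamma<0$, $m\ge2$ and $E,\delta>0$. There are $E'$ and $\mu_0$ such that, for all $\mu\ge\mu_0$ and $\eta>0$, there is a time $T$ with the following property.

Let $\phi$ be real, smooth and supported in an interval $[X_-,X_+]$ of length at most $m$, with $\|\phi\|^2\le\mu$ and $H(\phi)\le E\mu^2$. Put $S(\tau)=[X_-,X_++1]-2K_{m+1}\tau$. There is a real $g\in C_c^\infty(X_+,X_++1)$ with $\|g\|^2\le\delta\mu$ such that the solution $(a_m,a_{m+1},b_m)$ of the $m$-th triad with data $(\phi,0,g)$ satisfies:

(i) $a_m$ and $a_{m+1}$ vanish to the left of $S(\tau)$, and $a_{m+1}$ and $b_m$ vanish to its right.

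(ii) There are a time $\tau'\le T$ and a real smooth $\tilde\phi$, supported in $S(\tau')$, such that
\begin{gather*}
\|\phi\|^2-\delta\mu\le\|\tilde\phi\|^2\le\mu,\qquad H(\tilde\phi)\le E'\mu^2,\\
\|a_{m+1}(\tau')-\tilde\phi\|+\|(a_m,b_m)(\tau')\|_{L^2(S(\tau'))}\le\eta .
\end{gather*}
\end{lem}

\begin{proof}
Part (i) holds for any such $g$ by finite speed of propagation. Indeed, each of the pairs $(a_m,a_{m+1})$ and $(a_{m+1},b_m)$ solves a homogeneous linear system, and $2K_m<2K_{m+1}<3m^2$.

For (ii), assume $X_+=0$ and use \eqref{change}. Constants may depend on $m$ and $E$. We have $\kappa<0$ and $|\kappa|\approx\mu$. Fix a real $h_0\in C_c^\infty(0,\infty)$ with $\int h_0=\pi/2$ and $\|h_0\|$ small. Let $h(y)=|\kappa|h_0(|\kappa|y)$, and let $g$ be the corresponding value of $b_m$ at $\tau=0$. Then $\|g\|^2\le C\mu\|h_0\|^2\le\delta\mu$, and $g$ is supported in $(0,1)$ if $\mu$ is large.

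For $y\le0$ the solution is the free wave $a_m$. So $(p,q)$ is the real solution of \eqref{triad} with data $(p_0,0)$ at $y=0$, where $\|p_0\|^2=\|\phi\|^2/\mu\le1$. Using $\partial_zr=\kappa pq$, we compute
\[
\frac d{dy}\int(p_z^2+q_z^2)\,dz=2\kappa\int p^2(q^2)_z\,dz,\qquad
\frac d{dy}\int(p^2+q^2)^2dz=4\nu\int p^2(q^2)_z\,dz .
\]
Since $\kappa<0$, this yields a positive conserved quantity. With the bound on $H(\phi)$ we get
\begin{align}\label{higher}
\int p_z^2+q_z^2+\frac{|\kappa|}{2\nu}(p^2+q^2)^2\,dz\lesssim\mu\qquad\text{for all }y\ge0.
\end{align}

We next show that most of the mass is transferred. Let $\Theta$ solve \eqref{SG} with $h_0$ in place of $h$ and $\Theta(0,\cdot)=0$. Then $\partial_y(\Theta_\zeta^2)=\partial_\zeta(\cos^2\Theta)$. Beyond the support of $h_0$ we have $\Theta(y,0)=\pi/2$, and therefore
\[
\frac d{dy}\int_{-1}^0(1+\zeta)\Theta_\zeta^2\,d\zeta=-\int_{-1}^0\cos^2\Theta\,d\zeta .
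\]
So there is a $Y$ beyond the support of $h_0$, independent of $\mu$ and $\phi$, with $\int_{-1}^0\cos^2\Theta(Y,\zeta)d\zeta\le\delta/2$. By \eqref{explicit} and scaling, the solution of \eqref{triad} with $\nu$ replaced by $0$ has first component $p_0\cos\Theta(|\kappa|y,-\int_z^\infty p_0^2)$. At $y_1=Y/|\kappa|$ its squared norm is at most $\delta/2$.

We compare it with the true solution on $[0,y_1]$, treating the transport terms as a forcing. By \eqref{higher}, this forcing is $O(\mu^{-1/2})$ in $L^1_yL^2_z$. The Lipschitz constant $|h|+C|\kappa|$ of the other terms has an integral bounded independently of $\mu$. Gronwall's inequality gives $\|p(y_1)\|^2\le\delta$ for large $\mu$. For $y\ge y_1$ we have $h=0$, and so
\[
\frac d{dy}\|p\|^2=-\frac2\kappa\int rr_z\,dz=\frac{r(y,-\infty)^2}\kappa\le0 .
\]
We conclude that
\begin{align}\label{transfer}
\|p_0\|^2-\delta\le\|q(y)\|^2\le1,\qquad y\ge y_1 .
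\end{align}

It remains to separate the waves. By \eqref{char}, the strip $S$ is the set where $z+\nu y$ lies in a fixed bounded interval. Let $\chi$ be bounded and nondecreasing, with $\chi'=1$ on this interval. Then
\[
\frac d{dy}\int\chi(z+\nu y)(p^2+q^2)\,dz=2\nu\int\chi'(z+\nu y)p^2\,dz .
\]
For $y\ge y_1$, part (i) gives $|r|\le|\kappa|\,\|p(y)\|_{L^2(S)}\le|\kappa|$. It follows that $\iint_{S\cap\{y\ge y_1\}}(p^2+r^2)\le C(\mu)$. Hence, for any $\eta'>0$, there is a time $\tau'$, bounded independently of $\phi$, such that the set $S'=S\cap\{|\tau-\tau'|\le1\}$ lies in $\{y\ge y_1\}$ and
\[
\int_{S(\tau')}(a_m^2+b_m^2)\,dX+\iint_{S'}a_m^2\,dXd\tau\le\eta'.
\]

Take a line $y=\text{const}$ which meets $S(\tau')$. It crosses $S$ inside $S'$, because $3m^2-2K_{m+1}\ge m+1$. Let $\tilde\phi$ be the value at time $\tau'$ of the free wave of velocity $-2K_{m+1}$ which agrees with $a_{m+1}$ on this line. The bounds on $\|\tilde\phi\|$ and $H(\tilde\phi)$ follow from \eqref{transfer} and \eqref{higher}. The difference $a_{m+1}(\tau')-\tilde\phi$ is an integral of $b_ma_m$ along characteristics in $S'$, so its norm is at most $C(\mu)\sqrt{\eta'}$. We finish by taking $\eta'$ small.
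\end{proof}

We now prove the proposition. We start from $a_2(0)=\sqrt\mu\,\varphi$ and apply Lemma \ref{lem:step} for $m=2,\dots,n-1$, with $\delta/n$ in place of $\delta$. The function $\tilde\phi$ and the interval $S(\tau')$ of one step are the $\phi$ and $[X_-,X_+]$ of the next. The constants $E$ are determined successively and do not depend on $\mu$, so we can fix one $\mu$ which works for all steps. The accuracies $\eta_m$ are chosen below, and $T_m$ denote the corresponding times.

This defines a family $(\tilde a,\tilde b)$ on consecutive time intervals $I_m$, with $|I_m|\le T_m$, and strips $S_m$. On $I_m$ the $m$-th triad evolves as in the lemma, and all other components are transported freely. In particular, each function $g$ is transported back to $\tau=0$. At the end of $I_m$ we replace $\tilde a_{m+1}$ by $\tilde\phi$, and set $\tilde a_m$ and $\tilde b_m$ equal to zero on $S_m$. This is a jump of size at most $\eta_m$.

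We claim that $(\tilde a,\tilde b)$ solves \eqref{amp} exactly inside each $I_m$. Among the triads $j>m$, the only product to check is $\tilde b_{m+1}\tilde a_{m+1}$. It vanishes because $\tilde b_{m+1}$ lies to the right of $S_m$ at the end of $I_m$, and hence at all earlier times. For a triad $j<m$, the following holds from the end of $I_j$ on:
\begin{itemize}
\item $\tilde a_j$ lies to the right of $S_j$;
\item $\tilde a_{j+1}$ lies between the left edge of $S_{j+1}$ and the right edge of $S_j$;
\item $\tilde b_j$ lies to the left of $S_{j+1}$, because $3j^2\ge2K_{j+2}$ for $j\ge2$.
\end{itemize}
So the pairwise products of these three functions vanish, and the claim follows.

Let $(a,b)$ be the exact solution with the same smooth data, and let $\tau_*$ be the end of $I_{n-1}$. The $L^2$ norm of $(\tilde a,\tilde b)$ is bounded in terms of $n$ and $\mu$. By the Lipschitz property of the flow,
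\[
\|a_n(\tau_*)-\tilde a_n(\tau_*)\|\le\sum_{m=2}^{n-1}C(n,\mu,T_{m+1}+\dots+T_{n-1})\,\eta_m .
\]
We choose $\eta_{n-1},\eta_{n-2},\dots,\eta_2$, in this order, so that the sum is at most $\sqrt\mu/5$. Since $\|\tilde a_n(\tau_*)\|^2\ge(1-\delta)\mu\ge\mu/2$, we get $\|a_n(\tau_*)\|^2\ge\mu/4$. Also $\sum\|b_m(0)\|^2\le\delta\mu$ by construction. \qed

\section{Appendix}

The iterated integrals of order $j$ of a curve $c=(c_1,c_2)$ are the numbers
\[
\int_{y_1<\dots<y_j}c_{i_1}'(y_1)\cdots c_{i_j}'(y_j)\,dy_1\cdots dy_j,\qquad i_1,\dots,i_j\in\{1,2\}.
\]

\begin{lem}\label{lem:curve}
For every $J\ge1$ there is a smooth real function $\vartheta$ on $[-1,1]$, with $\vartheta=0$ near $-1$ and $e^{i\vartheta}=i$ near $1$, such that the curve with $c'=(\cos2\vartheta,\sin2\vartheta)$ has vanishing iterated integrals of orders $1,\dots,J$.
\end{lem}

\begin{proof}
Call a smooth unit speed curve a turn if its tangent is $(1,0)$ near the start and $(-1,0)$ near the end. Suppose that $c$ is a turn whose iterated integrals of orders $1,\dots,j-1$ vanish. For $j=1$ any turn will do.

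Splitting the domain of integration shows that, among curves with this vanishing property, the iterated integrals of order $j$ add under concatenation, and those of lower order remain zero; see \cite{Chen}. Let $\check c$ be $c$ traversed backwards, which is again a turn. The curve $c$ followed by $\check c$ has no nonzero iterated integrals, so reversal changes the sign of those of order $j$. Multiplying a curve by a real number $\lambda$ multiplies them by $\lambda^j$.

Let $\tilde c=-2^{1/j}c$ if $j$ is odd, and $\tilde c=-2^{1/j}\check c$ if $j$ is even. Its integrals of order $j$ are $-2$ times those of $c$, and its tangent goes from $(-1,0)$ to $(1,0)$. The concatenation of $c,\tilde c,c$, parametrized by arc length, is therefore a turn whose iterated integrals of orders $1,\dots,j$ vanish.

After $J$ such steps we rescale the curve to length $2$ and write $c'=(\cos2\vartheta,\sin2\vartheta)$ with $\vartheta(-1)=0$. Then $e^{i\vartheta(1)}=\pm i$, and we replace $\vartheta$ by $-\vartheta$ if necessary.
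\end{proof}

\end{document}
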